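\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Atrg}{A^{\mathrm{tr}}_g}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\mv}{mv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Small triangulations of cubes and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

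\begin{document}

\begin{abstract}
We determine, up to an exponential factor, the least number $t(g)$ of simplices in a triangulation of the $g$-dimensional cube. Earlier constructions use about $0.816^g\,g!$ simplices. By integrating over secondary cones, we show that $\pi^g\sqrt{g!}$ suffice. We also raise the known lower bound by an exponential factor, so that $t(g)^{1/g}/\sqrt g$ eventually lies between $\pi/e-o(1)$ and $\pi/\sqrt e$. Finally, we prove that the smallest Delone triangulation of a lattice of rank $g$ has $g^{g/2+o(g)}$ simplices up to translation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how few simplices are needed to triangulate a cube, or a lattice, of high dimension.

The question for the cube goes back to the 1970s and to simplicial algorithms for finding fixed points \cite{mara,todd}. Let $t(g)$ be the least number of $g$-simplices in a triangulation of $[0,1]^g$ with no new vertices. The standard triangulation has $g!$ simplices, and the value of $t(g)$ has been computed for $g\le 7$ \cite{ha}. A product construction of Haiman \cite{haiman} shows that the limit
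\[ \rho=\lim_{g\to\infty}\bigl(t(g)/g!\bigr)^{1/g} \]
exists and is less than $1$, and Orden and Santos \cite{os} proved that $\rho\le 0.816$. The lower bounds are of a different order. Hadamard's inequality gives $t(g)\ge 2^g g!\,(g+1)^{-(g+1)/2}$. Smith \cite{smith} improved this using hyperbolic volume, and Glazyrin \cite{glazyrin} obtained $t(g)\ge (g+1)^{(g-1)/2}$. These are the best asymptotic bounds we know of. They leave open whether $t(g)$ behaves like $g!$ or like its square root, and even whether $\rho$ is positive. See \cite{drs,os} for accounts of the problem.

There is also a periodic version, raised by Santos, Sch\"urmann, and Vallentin \cite{ssv}. Let $\dt(g)$ be the least number of translation classes of $g$-simplices in a Delone triangulation of a lattice of rank $g$. Here the gap is wider: the lower bound in \cite{ssv} is exponential in $g$, and the upper bound has the form $c^g g!$.

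A related setting appears in Chan's study \cite{chan} of the tropical Torelli map, which builds on work of Brannetti, Melo, and Viviani \cite{bmv}. There, a quadratic form is viewed as a height function on $\Z^g$, and the moduli space $\Atrg$ of tropical abelian varieties is assembled by sorting the forms into secondary cones, one for each subdivision they induce. The cones themselves are due to Voronoi \cite{voronoi} and, for finite point sets, to Gelfand, Kapranov, and Zelevinsky \cite{gkz}. Both of our problems fit this picture. The number $\dt(g)$ is a minimum over the maximal cells of $\Atrg$, and the cube is the Delone polytope that \cite[\S5]{chan} attaches to the free matroid. We measure the cones instead of listing them. For a well-chosen measure, the total mass of the cones whose triangulations contain a given simplex can be computed or bounded, and the average triangulation turns out to be small.

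Several ideas are borrowed. The change of variables in Proposition~\ref{p:mass} is a discrete form of the one used for Poisson--Delaunay mosaics \cite[Chapter 10]{sw}, and independent random heights were studied in dimension one by Baccelli and Tran \cite{bt}. The square root in Theorem~\ref{t:general} parallels the square root laws for real zeros of random polynomial systems \cite{ek,mr}. Our lower bound for the cube follows Smith in using a weighted volume, and Glazyrin in using a determinant bound that depends on the column sums. For lattices we rely on work of Rogers \cite{rogers58,rogers59} and of Regev and Stephens-Davidowitz \cite{rs}.

Section 2 reviews secondary cones. In Section 3 we prove our main result, Theorem~\ref{t:cube}:
\[ t(g)\le \pi^g\sqrt{g!/(g+1)}. \]
In particular $\rho=0$, and $t(g)=\sqrt{g!}\,e^{\Theta(g)}$. The same method treats all products of simplices. In Section 4 we improve Glazyrin's bound to
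\[ t(g)\ge \bigl(\pi/e-o(1)\bigr)^g g^{g/2}; \]
this is Theorem~\ref{t:lower}, and it holds for arbitrary covers of the cube by simplices inside it. Table~\ref{tab:bounds} compares the old and new bounds. We do not determine the exact exponential rate. In Section 5 we return to $\Atrg$ and prove Theorem~\ref{t:delone}:
\[ \dt(g)=g^{g/2}e^{O(g\log\log g)}. \]

\section{Secondary cones}

In this section we recall how a height function produces a subdivision, first for a finite set and then for $\Z^g$. Good references are \cite{drs} and \cite[\S4.2]{chan}.

\subsection{Triangulations of a finite set}
Let $A\subset\R^g$ be a finite set that affinely spans $\R^g$. We identify a simplex with its vertex set when convenient. For $\Delta=\{v_0,\dots,v_g\}$, the {\bf normalized volume} is
\[ \Vol(\Delta)=\left|\det\begin{pmatrix}1&\cdots&1\\ v_0&\cdots&v_g\end{pmatrix}\right|=g!\,\vol(\conv\Delta). \]

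\begin{definition}
A {\bf triangulation} of $A$ is a geometric simplicial complex $T$ with vertices in $A$ and support $\conv A$. Its {\bf size} $|T|$ is the number of its $g$-simplices. We write $t(A)$ for the least size of a triangulation of $A$, so that $t(g)=t(\{0,1\}^g)$.
\end{definition}

\begin{definition}
A {\bf height function} $h\in\R^A$ induces a subdivision $T(h)$ of $\conv A$. Its cells are the polytopes
\[ \conv\{x\in A: h(x)=\ell(x)\}, \]
where $\ell$ runs over the affine functions with $\ell\le h$ on $A$. Such subdivisions are called {\bf regular}. The height functions that induce a given subdivision form its {\bf secondary cone}.
\end{definition}

Call $h$ {\bf generic} if it agrees with no affine function on an affinely dependent subset of $A$. This excludes finitely many hyperplanes in $\R^A$, and it ensures that $T(h)$ is a triangulation.

Let $\Delta\subseteq A$ be a $g$-simplex, and let $\ell_{\Delta,h}$ be the affine function that agrees with $h$ on $\Delta$. A generic $h$ satisfies $\Delta\in T(h)$ exactly when it lies in the cone
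\[ K_\Delta=\{h\in\R^A: h(x)>\ell_{\Delta,h}(x)\text{ for all }x\in A\setminus\Delta\}. \]
Thus, up to a null set, $K_\Delta$ is the union of the secondary cones of the triangulations containing $\Delta$. For any probability measure with a density on $\R^A$, we therefore have
\begin{equation}\label{e:average}
\E\,|T(h)|=\sum_\Delta \P(K_\Delta).
\end{equation}

The next identity enters both our upper and our lower bounds. For a probability distribution $p$ on $A$, let $\Cov(p)$ be its $g\times g$ covariance matrix.

\begin{lemma}\label{l:cb}
With the sum taken over all $(g+1)$-element subsets of $A$,
\[ \det\Cov(p)=\sum_{\Delta}\Vol(\Delta)^2\prod_{x\in\Delta}p(x). \]
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the right side is the determinant of $\sum_x p(x)\binom1x\binom1x^{T}$. The upper left entry of this matrix is $1$, and the Schur complement of that entry is $\Cov(p)$.
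\end{proof}

\subsection{Delone triangulations}
Now replace $A$ by $\Z^g$, and take for $h$ a positive definite quadratic form $Q$. The same recipe gives the {\bf Delone subdivision} $\Del(Q)$, which is invariant under $\Z^g$. By Voronoi's theory, the secondary cones are rational polyhedral cones in the space of symmetric matrices, and the full-dimensional ones are exactly those for which $\Del(Q)$ is a triangulation. Their $GL_g(\Z)$-orbits index the maximal cells of $\Atrg$.

\begin{definition}
The {\bf size} of a Delone triangulation is the number of its $g$-simplices modulo $\Z^g$. We write $\dt(g)$ for the least size of a Delone triangulation, and $\mv(g)$ for the largest normalized volume of a $g$-simplex in one.
\end{definition}

The normalized volumes of the translation classes add up to $g!$, so
\begin{equation}\label{e:dtmv}
\dt(g)\,\mv(g)\ge g!.
\end{equation}

\begin{example}
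In \cite[\S5]{chan}, a simple regular matroid, represented by a totally unimodular matrix with columns $v_i$, gives the secondary cone spanned by the forms $v_iv_i^T$. The identity matrix gives the positive diagonal forms, whose Delone subdivision is the tiling by unit cubes. So each maximal secondary cone having this cone as a face restricts to a triangulation of $[0,1]^g$. In the next section we allow all height functions on the cube, and not only quadratic ones.
\end{example}

\section{Small triangulations of the cube}

Our aim here is to choose a measure for which the terms of \eqref{e:average} have a closed form. We do this in \S3.1, and we bound the sum in \S3.2.

\subsection{A measure on height functions}

\begin{construction}\label{c:heights}
Let the heights $h(x)$, for $x\in A$, be independent, with
\[ \P(h(x)>u)=\exp(-e^u)\qquad(u\in\R). \]
So each height is the logarithm of a standard exponential variable, and has the Gumbel density $e^u\exp(-e^u)$.
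\end{construction}

For $a\in\R^g$, define a probability distribution $p_a$ on $A$ by
\[ p_a(x)=\frac{e^{\langle a,x\rangle}}{Z(a)},\qquad Z(a)=\sum_{x\in A}e^{\langle a,x\rangle}. \]

\begin{proposition}\label{p:mass}
For every $g$-simplex $\Delta\subseteq A$,
\[ \P(K_\Delta)=g!\,\Vol(\Delta)\int_{\R^g}\prod_{x\in\Delta}p_a(x)\,da. \]
\end{proposition}

\begin{proof}
Write $\ell_{\Delta,h}(x)=\ell(x)=b+\langle a,x\rangle$. The linear map taking $(b,a)$ to the heights $(h(x))_{x\in\Delta}$ has determinant $\pm\Vol(\Delta)$. Hence $(b,a)$ has density
\[ \Vol(\Delta)\prod_{x\in\Delta}e^{\ell(x)}\exp(-e^{\ell(x)}). \]
Given $(b,a)$, the remaining heights all exceed $\ell$ with probability $\prod_{x\notin\Delta}\exp(-e^{\ell(x)})$. Multiplying and integrating, we find
\[ \P(K_\Delta)=\Vol(\Delta)\int_{\R^g}\prod_{x\in\Delta}e^{\langle a,x\rangle}\int_\R e^{(g+1)b}\exp\bigl(-e^bZ(a)\bigr)\,db\,da. \]
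The substitution $u=e^bZ(a)$ shows that the inner integral is $g!/Z(a)^{g+1}$.
\end{proof}

\begin{example}\label{e:three}
Let $A=\{0,1\}^g$. Under $p_a$ the coordinates are independent, and the $i$-th equals $1$ with probability $q_i=e^{a_i}/(1+e^{a_i})$. Suppose that $k_i$ vertices of $\Delta$ have $i$-th coordinate $1$. Since $dq_i=q_i(1-q_i)\,da_i$, the integral is a product of beta integrals:
\[ \P(K_\Delta)=g!\,\Vol(\Delta)\prod_{i=1}^g\frac{(k_i-1)!\,(g-k_i)!}{g!}. \]
Table~\ref{tab:three} lists the values for the $58$ tetrahedra in the $3$-cube. The expected size is $53/9$. As a check, the expected total normalized volume comes out to $6$.
\end{example}

\begin{table}[h]
\begin{tabular}{c|c|c|c}
representative & number & $\Vol(\Delta)$ & $\P(K_\Delta)$\\
\hline
$000,100,010,001$ & 8 & 1 & $2/9$\\
$000,100,110,111$ & 24 & 1 & $1/9$\\
$000,100,010,111$ & 24 & 1 & $1/18$\\
$000,110,101,011$ & 2 & 2 & $1/18$
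\end{tabular}
\medskip
\caption{Tetrahedra in the $3$-cube, up to symmetry.}\label{tab:three}
\end{table}

\subsection{The upper bound}
Put
\[ F(A)=\int_{\R^g}\sqrt{\det\Cov(p_a)}\,da. \]
In statistical language, this is the volume of the family $\{p_a\}$ in the Fisher metric.

\begin{theorem}\label{t:general}
Every finite set $A$ that affinely spans $\R^g$ has a regular triangulation of size at most $F(A)\sqrt{g!/(g+1)}$.
\end{theorem}

\begin{proof}
Write $p_a^\Delta=\prod_{x\in\Delta}p_a(x)$. By \eqref{e:average} and Proposition~\ref{p:mass},
\[ \E\,|T(h)|=g!\int_{\R^g}\sum_\Delta\Vol(\Delta)\,p_a^\Delta\,da. \]
Each $p_a^\Delta$ occurs $(g+1)!$ times in the expansion of $\bigl(\sum_xp_a(x)\bigr)^{g+1}=1$, so $\sum_\Delta p_a^\Delta\le 1/(g+1)!$. The Cauchy--Schwarz inequality and Lemma~\ref{l:cb} now give
\[ \Bigl(\sum_\Delta\Vol(\Delta)\,p_a^\Delta\Bigr)^2\le\Bigl(\sum_\Delta p_a^\Delta\Bigr)\Bigl(\sum_\Delta\Vol(\Delta)^2p_a^\Delta\Bigr)\le\frac{\det\Cov(p_a)}{(g+1)!}. \]
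Therefore $\E\,|T(h)|\le g!\,F(A)/\sqrt{(g+1)!}$. Some generic $h$ has $|T(h)|$ at most this average.
\end{proof}

\begin{theorem}\label{t:cube}
For every $g\ge1$, the $g$-cube has a regular triangulation, with no new vertices, of size at most
\[ \pi^g\sqrt{\frac{g!}{g+1}}. \]
\end{theorem}

\begin{proof}
In the notation of Example~\ref{e:three}, the matrix $\Cov(p_a)$ is diagonal with entries $q_i(1-q_i)$. So
\[ F(\{0,1\}^g)=\left(\int_0^1\frac{dq}{\sqrt{q(1-q)}}\right)^g=\pi^g, \]
and Theorem~\ref{t:general} applies.
\end{proof}

\begin{remark}
Small triangulations are thus easy to describe. By Markov's inequality, one draw from Construction~\ref{c:heights} gives a triangulation of at most twice this size with probability at least $1/2$.
\end{remark}

\subsection{Products of simplices}
For any product of simplices, Theorem~\ref{t:general} is sharp up to an exponential factor. Let $S_k=\{0,e_1,\dots,e_k\}\subset\R^k$, and let $\lambda_0,\dots,\lambda_k$ be the barycentric coordinates on $\conv S_k$. We need the Dirichlet integral
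\[ F_k=\int_{\conv S_k}\frac{d\lambda_1\cdots d\lambda_k}{\sqrt{\lambda_0\cdots\lambda_k}}=\frac{\pi^{(k+1)/2}}{\Gamma\bigl(\frac{k+1}2\bigr)}. \]

\begin{theorem}\label{t:products}
Let $A=S_{k_1}\times\dots\times S_{k_r}$ and $g=k_1+\dots+k_r$. Then
\[ \frac{F_{k_1}\cdots F_{k_r}}{F_g}\le t(A)\le F_{k_1}\cdots F_{k_r}\sqrt{\frac{g!}{g+1}}. \]
The ratio of the two bounds is $O((2\pi)^{g/2})$.
\end{theorem}

\begin{proof}
On $S_k$, the mean of $p_a$ defines a diffeomorphism from $\R^k$ to the open simplex, with Jacobian $\det\Cov(p_a)=\lambda_0\cdots\lambda_k$. Hence $F(S_k)=F_k$. Since $F$ is multiplicative on products, the upper bound follows from Theorem~\ref{t:general}.

For $x\in\conv A$, let $\Pi(x)$ be the product of the barycentric coordinates of $x$ in all $r$ factors. The measure $\Pi(x)^{-1/2}dx$ has total mass $F_{k_1}\cdots F_{k_r}$. Let $\Delta\subseteq A$ be a $g$-simplex, and let $x$ be a point of it with barycentric coordinates $y=(y_0,\dots,y_g)$. View $y$ as a distribution on $\Delta$. The determinant of a positive semidefinite matrix is at most the product of the determinants of its diagonal blocks. So Lemma~\ref{l:cb}, applied to $y$ and to its $r$ marginals, gives
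\[ \Vol(\Delta)^2\,y_0\cdots y_g=\det\Cov(y)\le\Pi(x). \]
As $dx=\Vol(\Delta)\,dy_1\cdots dy_g$, the simplex has mass at most $F_g$. This proves the lower bound. The last claim is Stirling's formula.
\end{proof}

\section{A lower bound for the cube}

For the cube, the lower bound in Theorem~\ref{t:products} is weaker than Glazyrin's. In this section we estimate essentially the same measure more carefully, and gain an exponential factor over his bound.

Let $\kappa(g)$ be the least number of simplices contained in $[0,1]^g$ whose union is $[0,1]^g$. The simplices may overlap, and their vertices are arbitrary. Clearly $\kappa(g)\le t(g)$.

\begin{theorem}\label{t:lower}
We have
\[ \kappa(g)\ge\left(\frac\pi e\right)^g g^{g/2}\exp\bigl(-O(g^{6/7}\log g)\bigr). \]
\end{theorem}

The plan is to cover a simplex by a few pieces of small diameter, and to bound the volume of each piece in terms of its centroid.

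\begin{lemma}\label{l:centroid}
Let $P$ be a convex body contained in a simplex $\Delta\subseteq[0,1]^g$, and let $c$ be the centroid of $P$. Then
\[ \vol(P)\le e^g(g+1)^{-(g-1)/2}\prod_{i=1}^g\sqrt{c_i(1-c_i)}. \]
\end{lemma}

\begin{proof}
Let $\lambda_0,\dots,\lambda_g$ be barycentric coordinates on $\Delta$, and let $y_j>0$ be their values at $c$. Number the vertices so that $y_0\ge1/(g+1)$. The map $(\lambda_1,\dots,\lambda_g)$ takes $P$ to a set $P'\subset\R^g_{\ge0}$ with volume $\vol(P)/\Vol(\Delta)$ and centroid $(y_1,\dots,y_g)$. By Jensen's inequality on $P'$,
\[ y_1\cdots y_g=\int_{\R_{\ge0}^g}\exp\Bigl(-\sum_{j=1}^g\lambda_j/y_j\Bigr)d\lambda\ge e^{-g}\vol(P'). \]
Writing $Y=y_0y_1\cdots y_g$, we get
\[ \vol(P)\le e^g(g+1)\Vol(\Delta)\,Y. \]

Now view $y$ as a distribution on the vertices of $\Delta$. Its $i$-th coordinate lies in $[0,1]$ and has mean $c_i$, so it has variance at most $c_i(1-c_i)$. Lemma~\ref{l:cb} and Hadamard's inequality give
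\[ \Vol(\Delta)\sqrt Y\le\prod_i\sqrt{c_i(1-c_i)}. \]
Finally, $\sqrt Y\le(g+1)^{-(g+1)/2}$ by the inequality of arithmetic and geometric means.
\end{proof}

The second lemma is Maurey's sampling argument \cite{pisier}.

\begin{lemma}\label{l:maurey}
For each integer $k\ge1$, a simplex $\Delta\subseteq[0,1]^g$ can be covered by $(g+1)^k$ closed balls of diameter $\sqrt{g/k}$.
\end{lemma}

\begin{proof}
Given $x\in\Delta$, sample $k$ vertices independently according to the barycentric coordinates of $x$, and let $z$ be their average. Each coordinate of a sample has variance at most $1/4$, so $\E|z-x|^2\le g/(4k)$. Hence $x$ is within $\frac12\sqrt{g/k}$ of one of the at most $(g+1)^k$ averages of $k$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
For $\delta>0$, let $\omega$ be the measure on $[0,1]^g$ with density
\[ w(x)=\prod_{i=1}^g\bigl(x_i(1-x_i)+\delta\bigr)^{-1/2}. \]
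Its total mass is $\bigl(\pi-2\arctan(2\sqrt\delta)\bigr)^g$. Each partial derivative of $\log w$ is at most $1/(2\delta)$ in absolute value.

Let $P$ be the intersection of a simplex $\Delta\subseteq[0,1]^g$ with one of the balls in Lemma~\ref{l:maurey}. Suppose that $P$ has positive volume, and let $c\in P$ be its centroid. Every $x\in P$ satisfies $\sum_i|x_i-c_i|\le g/\sqrt k$, so
\[ w(x)\le w(c)\exp\bigl(g/(2\delta\sqrt k)\bigr). \]
Lemma~\ref{l:centroid} gives $w(c)\vol(P)\le e^g(g+1)^{-(g-1)/2}$. Summing over the balls,
\[ \omega(\Delta)\le(g+1)^k\,e^g\,(g+1)^{-(g-1)/2}\exp\bigl(g/(2\delta\sqrt k)\bigr). \]

Take $k=\lceil g^{6/7}\rceil$ and $\delta=g^{-2/7}$. Then every simplex in the cube has mass at most $e^gg^{-g/2}\exp(O(g^{6/7}\log g))$, while the cube has mass $\pi^g\exp(-O(g^{6/7}))$. The theorem follows on dividing.
\end{proof}

Table~\ref{tab:bounds} puts the bounds on a common scale.

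\begin{table}[h]
\begin{tabular}{l|c|c}
source & lower bound & upper bound\\
\hline
Hadamard's inequality & $2/e\approx0.736$ & \\
Smith \cite{smith} & $\sqrt6/e\approx0.901$ & \\
Glazyrin \cite{glazyrin} & $1$ & \\
Orden--Santos \cite{os} & & $O(\sqrt g)$\\
Theorems \ref{t:lower} and \ref{t:cube} & $\pi/e\approx1.156$ & $\pi/\sqrt e\approx1.905$
\end{tabular}
\medskip
\caption{Asymptotic bounds for $t(g)^{1/g}/\sqrt g$.}\label{tab:bounds}
\end{table}

\begin{remark}
The remaining factor $\sqrt e$ is familiar. It is the exponential gap between Hadamard's bound $g^{g/2}$ and the root mean square $\sqrt{g!}$ of the determinant of a random sign matrix. We do not know whether $t(g)^{1/g}/\sqrt g$ converges.
\end{remark}

\section{Small Delone triangulations}

We now turn to the maximal cells of $\Atrg$. A quadratic form has too few parameters for Construction~\ref{c:heights} to apply, but the order of growth is nearly the same.

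\begin{theorem}\label{t:delone}
There is a constant $C$ such that, for all large $g$, both $\dt(g)$ and $\mv(g)$ lie between $g^{g/2}(\log g)^{-Cg}$ and $g^{g/2}(\log g)^{Cg}$.
\end{theorem}

Delone simplices of super-exponential volume were first constructed in \cite{ssv}. The new content here is the pair of upper bounds, which imply both lower bounds by \eqref{e:dtmv}. We bound $\mv(g)$ in \S5.1, and $\dt(g)$ in \S5.2 and \S5.3.

It is convenient to replace the form $Q=M^TM$ on $\Z^g$ by the lattice $L=M\Z^g$ in Euclidean space. The Delone cells are then the convex hulls of the lattice points on spheres with no lattice point inside. Let $\Vor(L)$ be the set of points in the span of $L$ for which $0$ is a nearest lattice point. The {\bf covering radius} $\mu(L)$ is the largest norm of a point of $\Vor(L)$. It bounds the circumradius of every Delone simplex.

\subsection{The volume of a Delone simplex}
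A lattice is {\bf stable} if it has determinant $1$ and each nonzero sublattice has determinant at least $1$. For a primitive sublattice $L'\subset L$, we identify $L/L'$ with the projection of $L$ orthogonally to $L'$. We use the canonical filtration of Stuhler and Grayson, together with a consequence of the reverse Minkowski theorem.

\begin{theorem}[{\cite[\S2 and \S6]{rs}}]\label{t:rs}
{\ }
\begin{enumerate}
\item Every lattice $L$ has a chain of primitive sublattices $0=L_0\subset\dots\subset L_r=L$ such that $L_i/L_{i-1}$ is $\delta_i$ times a stable lattice, with $0<\delta_1<\dots<\delta_r$.
\item There is a constant $C_0$ such that every stable lattice of rank $d$ has covering radius at most $C_0\sqrt d\,\log(2d)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{p:mv}
We have $\mv(g)\le\bigl(2C_0\sqrt g\,\log(2g)\bigr)^g$.
\end{proposition}

\begin{proof}
Take the chain of Theorem~\ref{t:rs} for a lattice $L$ of rank $g$. Let $d_i$ be the rank of $L_i/L_{i-1}$, and put $K=C_0\log(2g)$. Rounding in each quotient in turn, from the top down, shows that
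\[ \mu(L_i)^2\le\sum_{j\le i}\mu(L_j/L_{j-1})^2\le K^2\sum_{j\le i}d_j\delta_j^2. \]

The spans of the quotients decompose $\R^g$ orthogonally. Write $x=x_1+\dots+x_r$ accordingly, and let $\Phi(x)=\sum_jx_j/\delta_j$. Then $\det\Phi=1/\det L$. If $x\in\Vor(L)$, then $x_1+\dots+x_i\in\Vor(L_i)$, so
\[ \sum_{j\le i}|x_j|^2\le K^2\sum_{j\le i}d_j\delta_j^2\qquad(1\le i\le r). \]
Multiply the $i$-th inequality by $\delta_i^{-2}-\delta_{i+1}^{-2}>0$, reading $\delta_{r+1}^{-2}$ as $0$, and add. The result is $|\Phi(x)|^2\le K^2g$.

Let $0,v_1,\dots,v_g$ be the vertices of a Delone simplex with circumcenter $c$. Both $c$ and $v_j-c$ lie in the symmetric convex set $\Vor(L)$, and hence so does $v_j/2$. The normalized volume of the simplex, relative to $L$, is $|\det(\Phi v_1,\dots,\Phi v_g)|$. By Hadamard's inequality this is at most $(2K\sqrt g)^g$.
\end{proof}

\subsection{A measure on quadratic forms}
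To bound $\dt(g)$ we again average over secondary cones. We use the layered lattices by which Rogers \cite{rogers59} constructed thin coverings. They rest on the following theorem, which is also recalled in \cite{orw}.

\begin{theorem}[Rogers \cite{rogers58}]\label{t:rogers}
There are constants $\alpha,C_1>0$ such that the following holds for large $m$. Let $\Lambda\subset\R^m$ be a Haar-random lattice of determinant $1$. Then the balls of volume $\alpha m$ centered at the points of $\Lambda$ leave uncovered an expected fraction at most $C_1e^{-\alpha m}$ of space.
\end{theorem}

From now on $g$ is large. Let $k$ be the least integer with $2^k\ge(2/\alpha)\log g$, and put $m=g-k$.

\begin{construction}\label{c:forms}
Let $\Omega$ be the set of real $g\times g$ matrices
\[ M=\begin{pmatrix}B&Y\\0&I_k\end{pmatrix},\qquad \tfrac12\le\det B\le1, \]
with Lebesgue measure in the entries of $B$ and $Y$. The integer matrices in $\Omega$ form a group $G$. It acts freely on $\Omega$ by right multiplication, preserving the measure and the lattice $L_M=M\Z^g$. Thus $M\mapsto M^TM$ defines a map $\Omega/G\to\Atrg$.

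Put $\zeta_m=\zeta(2)\cdots\zeta(m)$. By the formula of Minkowski and Siegel \cite{siegel}, the set $\{0<\det B\le u\}$ has volume $\zeta_mu^m/m$ modulo $SL_m(\Z)$. Hence
\begin{equation}\label{e:volume}
\vol(\Omega/G)=\zeta_m\int_{1/2}^1u^{m-1}u^k\,du\ge\frac{\zeta_m}{2g}.
\end{equation}
We choose $M$ at random from the normalized measure on $\Omega/G$. Given $\det B$, the lattice $B\Z^m$ is a rescaled Haar-random lattice. Given $B$, the columns $y_1,\dots,y_k$ of $Y$ are independent and uniform in the torus $\R^m/B\Z^m$.
\end{construction}

Almost surely, $\Del(M^TM)$ is a triangulation. Indeed, the other secondary cones lie in countably many hyperplanes $\{\operatorname{tr}(HQ)=0\}$ with $H\ne0$ symmetric. For each such $H$, the polynomial $\operatorname{tr}(HM^TM)$ is nonconstant in the first row of $M$, so its zero set is null.

Let $r$ be the radius of a ball of volume $\alpha m$ in $\R^m$, and define $R>0$ by
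\[ R^2=(1+1/m)^2r^2+k. \]
By Stirling's formula, $r^2\sim m/(2\pi e)$. The next lemma is Rogers's argument, with the probability of success recorded.

\begin{lemma}\label{l:cover}
With probability at least $2^{-k-1}$, we have $\mu(L_M)\le R$.
\end{lemma}

\begin{proof}
Work in the torus $\R^m/B\Z^m$, with total measure $1$. Let $U_0$ be the set of points at distance more than $r$ from $0$. Put $U_i=U_{i-1}\cap(U_{i-1}+y_i)$, and let $\epsilon_i$ be the measure of $U_i$. So $U_k$ consists of the points at distance more than $r$ from every $Yw$ with $w\in\{0,1\}^k$.

Since $\det B\le1$, Theorem~\ref{t:rogers} gives $\E\,\epsilon_0\le C_1e^{-\alpha m}$. Hence $2\epsilon_0\le e^{-\alpha m/2}$ with probability at least $1/2$. Given $B,y_1,\dots,y_{i-1}$, the mean of $\epsilon_i$ is $\epsilon_{i-1}^2$, so $2\epsilon_i\le(2\epsilon_{i-1})^2$ with conditional probability at least $1/2$. With probability at least $2^{-k-1}$ all of these events occur, and then
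\[ \epsilon_0<\tfrac12,\qquad \epsilon_k\le\tfrac12\exp(-2^k\alpha m/2)\le\tfrac12m^{-m}. \]

Multiplication by $m$ maps the ball of radius $r/m$ about $0$ in the torus onto the ball of radius $r$, and it multiplies measure by at most $m^m$. So every ball of radius $r/m$ has measure at least $m^{-m}(1-\epsilon_0)>\epsilon_k$, and is not contained in $U_k$. Thus every point of $\R^m$ is within $(1+1/m)r$ of some $Bz+Yw$ with $z\in\Z^m$ and $w\in\{0,1\}^k$.

Any point of $\R^g$ can be moved into $\R^m\times[0,1]^k$ by a vector of $L_M$. It is then within $R$ of such a lattice point $(Bz+Yw,w)$.
\end{proof}

We also need a variant of Siegel's mean value theorem \cite{siegel}. It plays the part of Proposition~\ref{p:mass}. Let $\nu$ be the product of Lebesgue measure and counting measure on $\R^m\times\Z^k$.

\begin{lemma}\label{l:mean}
For every Borel function $f\ge0$ on $(\R^m\times\Z^k)^g$,
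\[ \E\sum f(x_1,\dots,x_g)\le4g\int f\,d\nu^g, \]
where the sum is over linearly independent $g$-tuples in $L_M$.
\end{lemma}

\begin{proof}
Regard $f$ as a function of the matrix with columns $x_i$. The sum is $\sum_Nf(MN)$, over nonsingular integer matrices $N$. The group $G$ acts freely on these from the left, so
\[ \int_{\Omega/G}\sum_Nf(MN)\,dM=\sum_{GN}\int_\Omega f(MN)\,dM, \]
with one term for each orbit $GN$.

Let $N'$ consist of the last $k$ rows of $N$. It depends only on the orbit, and it also forms the last $k$ rows of $MN$. Substitute $X=(B\ Y)N$ for the first $m$ rows, so that $dX=|\det N|^m\,dM$. The right side becomes
\[ \sum_{N'}\int_{\R^{m\times g}}f\binom X{N'}\,\theta(X,N')\,dX,\qquad\theta(X,N')=\sum|\det N|^{-m}. \]
Here $N'$ runs over integer matrices of rank $k$, and the last sum is over the orbits with last rows $N'$ for which $\det\binom X{N'}/\det N\in[\frac12,1]$. By \eqref{e:volume}, it suffices to prove that $\theta\le2\zeta_m$.

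Write the quotient of $\Z^g$ by the row lattice of $N'$ as $\Z^m\oplus D$, with $D$ finite of order $\tau$. An orbit is given by an $m$-tuple in this quotient, with linearly independent images in $\Z^m$, modulo $SL_m(\Z)$. If these images span a sublattice of index $d$, then $|\det N|=\tau d$. Each such sublattice accounts for $\tau^m$ orbits with a prescribed sign of $\det N$. By Hermite normal form, the number of sublattices of index $d$ is
\[ \sum_{d_1\cdots d_m=d}d_1^{m-1}d_2^{m-2}\cdots d_m^0. \]
Therefore, with $u=\bigl|\det\binom X{N'}\bigr|/\tau$,
\[ \theta(X,N')=\sum_{u\le d_1\cdots d_m\le2u}d_1^{-1}d_2^{-2}\cdots d_m^{-m}. \]
For fixed $d_2,\dots,d_m$, the integer $d_1$ ranges over an interval of the form $[v,2v]$, on which $\sum1/d_1\le2$. Summing over $d_2,\dots,d_m$ gives $\theta\le2\zeta_m$.
\end{proof}

\subsection{Counting the simplices}
Put $R_1=R\sqrt{1+3/g}$ and $s=R/(g\log g)$. We will apply Lemma~\ref{l:mean} to
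\[ f(x_1,\dots,x_g)=\vol\{z\in\R^g:|z|\le R_1\text{ and }|z-x_j|\le R_1\text{ for all }j\}. \]

\begin{lemma}\label{l:room}
If the simplex with vertices $0,x_1,\dots,x_g$ has circumradius at most $R$, then $f(x_1,\dots,x_g)\ge s^g$.
\end{lemma}

\begin{proof}
Let $c$ be the circumcenter, put $x_0=0$, and let $u$ be uniform in $[-s,s]^g$. Then $|u|^2\le R^2/g$. By Hoeffding's inequality,
\[ \P\bigl(|\langle u,c-x_j\rangle|>R^2/g\bigr)\le2\exp\bigl(-\tfrac12\log^2g\bigr)\qquad(0\le j\le g). \]
Since $g$ is large, with probability at least $1/2$ none of these $g+1$ events occurs. In that case $|c+u-x_j|^2\le R^2+3R^2/g$ for all $j$. So $f\ge\frac12(2s)^g\ge s^g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:delone}]
By Proposition~\ref{p:mv} and \eqref{e:dtmv}, only the upper bound on $\dt(g)$ remains.

First we estimate $\int f\,d\nu^g$. We have $R_1^2=r^2(1+O(k/g))$, so a ball of radius $R_1$ in $\R^m$ has volume $V=\alpha m\,e^{O(k)}$. Consider a ball of radius $R_1$ in $\R^g$, centered at $(z',z'')\in\R^m\times\R^k$. Its slice over $w\in\Z^k$, if nonempty, has $m$-volume
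\[ V\bigl(1-|w-z''|^2/R_1^2\bigr)^{m/2}\le Ve^{-|w-z''|^2}, \]
because $m/(2R_1^2)\to\pi e>1$. Also $\sum_{n\in\Z}e^{-(n-u)^2}\le1+\sqrt\pi<3$ for all real $u$. So the ball has $\nu$-measure at most
\[ W=3^kV=g\,(\log g)^{O(1)}. \]
Averaging over $z''\in[0,1]^k$ shows that its Lebesgue volume is also at most $W$. Integrating first in $x_1,\dots,x_g$ and then in $z$, we get $\int f\,d\nu^g\le W^{g+1}$.

By Lemmas \ref{l:cover} and \ref{l:mean}, there is an $M$ for which $\Del(M^TM)$ is a triangulation, $\mu(L_M)\le R$, and
\[ \sum f(x_1,\dots,x_g)\le2^{k+3}g\,W^{g+1}. \]
Each translation class of Delone $g$-simplices contributes $(g+1)!$ tuples to this sum: order the vertices, and translate the first one to $0$. All of these tuples are distinct, and each has $f\ge s^g$ by Lemma~\ref{l:room}. Since $1/s=O(\sqrt g\,\log g)$, we conclude that
\[ \dt(g)\le\frac{2^{k+3}g\,W^{g+1}}{(g+1)!\;s^g}\le g^{g/2}(\log g)^{O(g)}.\qedhere \]
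\end{proof}

\begin{remark}
If $\Del(Q)$ is a triangulation of size $n$, then the Voronoi polytope of $Q$ has $(g+1)n$ vertices. So, over the maximal cells of $\Atrg$, the least number of vertices is $g^{g/2+o(g)}$. The permutohedron, which belongs to the graphic matroid of $K_{g+1}$, has $(g+1)!$.
\end{remark}

\begin{remark}
We do not know whether one triangulation can serve for both of our problems. That is, does some maximal secondary cone having the diagonal forms as a face give a triangulation of size $g^{g/2+o(g)}$? This amounts to asking for a version of Theorem~\ref{t:cube} with quadratic heights.
\end{remark}

\end{document}
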